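\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Si}{\Sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\zz}{\mathfrak z}
\newcommand{\TT}{\mathcal T}
\newcommand{\WW}{\mathcal W}
\newcommand{\XX}{\mathcal X}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\St}{\mathcal S}
\newcommand{\Loj}{\L{}ojasiewicz}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{\L{}ojasiewicz inequalities near arbitrary bubble trees\\ for the $H$-functional}
\author{Claude}
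\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove \Loj{} inequalities for the $H$-functional, with $H$ constant, at every energy level and on every closed oriented surface. Nothing is assumed about the base map or about the number, degrees, relative positions or non-degeneracy of the bubbles. In particular, the critical values of the functional form a discrete set. Malchiodi, Rupflin and Sharp had treated one bubble of degree one on a constant base map.

For the proof we construct, near any bubble tree, a finite-dimensional family of almost critical points from real analytic data. The errors that this creates in the necks are controlled through the zero curvature form of the equation.
\end{abstract}

\section{Introduction}

The \Loj{} inequality of Simon \cite{Simon} describes an analytic energy near one of its critical points. For conformally invariant energies on surfaces this is not enough, since almost critical points can split into a base map and several bubbles. To decide whether critical values can accumulate, or whether a gradient flow has a unique limit, one needs inequalities that hold near such bubble trees.

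These are known for particular classes of trees. Topping \cite{Top} and Waldron \cite{Wal} allow many bubbles for maps between two-spheres, where harmonic maps are holomorphic or antiholomorphic. For harmonic maps into analytic targets, Rupflin treats one bubble on a constant base map \cite{Rup1} and certain pairs of harmonic spheres \cite{Rup2}; see also the recent work of Rupflin, Waldron and Woodward \cite{RWW}. For such targets, the discreteness of the energy spectrum is a conjecture of Simon and Lin, discussed in \cite{Rup2}. Jin, Xiong and Zhou \cite{JXZ} obtain related estimates near several bubbles for the Yamabe functional on domains.

In this paper we treat all bubble trees of the $H$-functional
\[
E(u)=\frac12\int_\Si|\nabla u|^2\,dV_g-\frac23\int_\Si u\cdot(u_{x_1}\times u_{x_2})\,dx .
\]
Here $(\Si,g)$ is a closed, connected, oriented Riemannian surface, and $u$ belongs to the space $\dot H^1$ of maps in $H^1(\Si,\R^3)$ modulo constants, with norm $\|u\|=\|\nabla u\|_{L^2}$. We write $H^{-1}$ for the dual space. We compute $L^2$ norms with the representative of mean zero, and set $\|dE(u)\|_{L^2}=\infty$ if $dE(u)\notin L^2$. In oriented isothermal coordinates the critical points solve
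\begin{equation}\label{eq:H}
-\Delta u=2\,u_{x_1}\times u_{x_2}.
\end{equation}
On the sphere they are, up to constants, the maps $\pi\circ Q$, where $Q$ is rational and $\pi(x)=\frac{(2x,1-|x|^2)}{1+|x|^2}$ is the inverse stereographic projection. Such a map has energy $\frac{4\pi}3\deg Q$, see \cite[Lemma A.1]{BC}.

The closest earlier work is that of Malchiodi, Rupflin and Sharp \cite{MRS}. For $\Si$ of positive genus they show that critical values cannot accumulate at $\frac{4\pi}3$, and that
\begin{equation}\label{eq:MRS}
\big|E(u)-\tfrac{4\pi}3\big|\le C\big(1+\big|\log\|dE(u)\|_{L^2}\big|\big)\|dE(u)\|_{L^2}^2
\end{equation}
when $E(u)$ is close to $\frac{4\pi}{3}$. They also bound the bubble scale and the distance to a set of adapted bubbles. At this level the only bubble tree is a single bubble of degree one on a constant map. That bubble is non-degenerate, and the leading term in the expansion of the energy has a sign. At higher levels bubbles interact and can form on top of one another, and they can be degenerate, as shown by Guerra, Lamy and Zemas \cite{GLZ}.

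Our first result extends the energy gap of \cite{MRS} to all levels.

\begin{theorem}\label{t:gap}
On every closed oriented Riemannian surface, $E$ has only finitely many critical values in each bounded interval.
\end{theorem}

It is a consequence of our main result.

\begin{theorem}\label{t:main}
Let $(\Si,g)$ be a closed oriented Riemannian surface and let $\bar E\in\R$. There are $\eps,\alpha,C>0$ such that every $u\in\dot H^1$ with $|E(u)-\bar E|<\eps$ satisfies
\[
|E(u)-\bar E|\le C\,\|dE(u)\|_{L^2}^{1+\alpha}.
\]
\end{theorem}

We also obtain estimates in terms of the $H^{-1}$ norm, which include bounds on a distance and on the bubble scale. Let $\mathcal C(\bar E)$ be the set of critical points $\om$ with $\bar E-E(\om)\in\frac{4\pi}3\N_0$; it contains all base maps that can occur at level $\bar E$. Let $r(u)$ be the infimum of the radii of balls on which $\int|\nabla u|^2\ge4\pi$. For the bubble $\pi(\lambda\,\cdot)$ on the plane this radius is $\lambda^{-1}$.

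\begin{theorem}\label{t:weak}
Let $(\Si,g)$ and $\bar E$ be as above. There are $\eps,\alpha,C>0$ such that every $u\in \dot H^1$ with $|E(u)-\bar E|+\|dE(u)\|_{H^{-1}}<\eps$ satisfies
\[
|E(u)-\bar E|+\dist_{L^2}\big(u,\mathcal C(\bar E)\big)\le C\|dE(u)\|_{H^{-1}}^\alpha .
\]
If $\bar E$ is not a critical value, then also $r(u)\le C\|dE(u)\|_{H^{-1}}^\alpha$.
\end{theorem}

In the course of the proof we bound the $\dot H^1$ distance to a finite-dimensional set of adapted bubble trees linearly by $\|dE\|_{H^{-1}}$, see Proposition \ref{p:approx}. Section \ref{s:cons} contains applications to the Wente energy and to the gradient flow of $E$.

As in \cite{Simon}, the exponent $\alpha$ is not explicit. At the single level $\frac{4\pi}3$ the exponents of \cite{MRS} are therefore more precise than ours. However, \eqref{eq:MRS} fails already at the level $\frac{8\pi}3$, and there is no universal choice of $\alpha$.

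\begin{prop}\label{p:example}
If $1\le k\le\operatorname{genus}(\Si)$ and $\bar E=\frac{4\pi k}3$, then the exponent in Theorem \ref{t:main} must satisfy $\alpha\le\frac1{2k-1}$.
\end{prop}

As in \cite{MRS}, we compare almost critical points with a finite-dimensional family of maps on the original surface. Instead of expanding the energy along this family, we want to appeal to real analytic geometry. The obstacle lies in the necks $\{t\le|z|\le1\}$ between the components. If \eqref{eq:H} is solved there by a series in $z$ and $t/z$, resonant terms produce logarithms. These are harmful: the function $t^2(1+a\log t)$ satisfies no \Loj{} inequality at $(a,t)=(0,0)$, as one sees along the curve $a(2\log t+1)=-2$.

We therefore leave the resonant terms unsolved. Together with a Lyapunov--Schmidt reduction on the components, this gives maps $\zz(p)$ built from data that are analytic in $p$, up to and including $t=0$. They solve \eqref{eq:H} up to a finite-dimensional obstruction $c(p)$ and infinitely many resonant terms. The key point of the paper, Lemma \ref{l:res}, is that \emph{the resonant terms are bounded by a small multiple of $|c(p)|$}. To see this we use that \eqref{eq:H} expresses the flatness of a loop of connections. Each neck bounds a disc, so the holonomy around it is small, and we recover the resonant terms from this holonomy.

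Several of the tools are borrowed. The loop of connections is that of Pohlmeyer \cite{Poh} and Uhlenbeck \cite{Uhl}. Separating positive from negative powers of the loop parameter underlies the method of Dorfmeister, Pedit and Wu \cite{DPW}, which Traizet \cite{Tra} has used, with Wiener algebras, to open nodes. Matching Cauchy data is a standard gluing technique, see Mazzeo and Pacard \cite{MP}, and setting resonant terms aside goes back to Poincar\'e and Dulac. Since Lemma \ref{l:res} uses the integrability of \eqref{eq:H}, we make no claim about harmonic maps into general analytic targets.

The paper is organised as follows. Section \ref{s:abstract} contains a finite-dimensional inequality. In Section \ref{s:main} we define the adapted bubble trees, state their properties and deduce the theorems, and in Section \ref{s:cons} we give the applications. The stated properties are proved in Sections \ref{s:analysis} and \ref{s:hol}, and Proposition \ref{p:example} in Section \ref{s:example}. The appendix deals with the compactness of Palais--Smale sequences.

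\section{An abstract result}\label{s:abstract}

We will not show that the energy of our family is analytic, only that its gradient has an analytic majorant. This suffices by the following variant of the classical argument of \Loj.

\begin{prop}\label{p:abstract}
Let $P\subset\R^N$ be a ball centred at $0$ and let $G:P\to[0,\infty)$ be real analytic with $G(0)=0$. There are $\alpha\in(0,1)$ and $C$ such that for all $p$ near $0$:
\begin{enumerate}
\item[(i)] there is a zero $p'$ of $G$ with $|p-p'|\le CG(p)^{\alpha/2}$.
\end{enumerate}
If $f:P\to\R$ is Lipschitz and $|\nabla f|\le C'\sqrt G$ almost everywhere, then for all $p$ near $0$:
\begin{enumerate}
\item[(ii)] $|f(p)-f(0)|\le CC'G(p)^{(1+\alpha)/2}$.
\end{enumerate}
\end{prop}

\begin{proof}
We use two results of \Loj{} \cite{Loj}, see also \cite{BM}. First, $G^{1-\alpha/2}\le C|\nabla G|$ near $0$ for some $\alpha\in(0,1)$. Second, a neighbourhood of $0$ in $G^{-1}(0)$ is a finite union of connected analytic submanifolds.

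Let $\gamma$ solve $\dot\gamma=-\nabla G(\gamma)$ with $\gamma(0)=p$. While $\gamma$ is near $0$ and $G(\gamma)>0$, we have $|\dot\gamma|\le-C\frac{d}{dt}G(\gamma)^{\alpha/2}$. For small $p$ the curve thus stays near $0$, has length at most $CG(p)^{\alpha/2}$, and converges to a zero $p'$ of $G$. This gives (i).

As $G$ is continuous, mollifying $f$ shows that its increment along any $C^1$ curve is at most $C'\int\sqrt G$, integrated with respect to arc length. Since $G$ decreases along $\gamma$, we get $|f(p)-f(p')|\le CC'G(p)^{(1+\alpha)/2}$. Moreover $f$ is constant on each of the finitely many submanifolds above. By continuity $f=f(0)$ on $G^{-1}(0)$ near $0$, and (ii) follows.
\end{proof}

\section{Proof of the main results}\label{s:main}

For maps into $\R^3$ we set
\[
\{u,\xi\}=(u_{x_1}\times\xi_{x_2}+\xi_{x_1}\times u_{x_2})\,dx_1\wedge dx_2,\qquad T(u,\xi,\psi)=\int_\Si\psi\cdot\{u,\xi\}.
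\]
The form $T$ is symmetric and vanishes if one entry is constant. By Wente's inequality \cite{Wen} it extends to $\dot H^1$ with $|T(u,\xi,\psi)|\le C\|u\|\|\xi\|\|\psi\|$. We regard $\Delta u$ and $dE(u)$ as distributional two-forms, which makes them conformally invariant. Then $E(u)=\frac12\|u\|^2-\frac13T(u,u,u)$ and
\[
dE(u)=-\Delta u-\{u,u\},\qquad d^2E(u)[\xi,\cdot]=-\Delta\xi-2\{u,\xi\},\qquad E(u)=\tfrac16\|u\|^2+\tfrac13dE(u)[u].
\]
In particular critical values are non-negative. Critical points are smooth \cite{Wen}. A \emph{Palais--Smale sequence at level $\bar E$} is a sequence with $E(u_n)\to\bar E$ and $\|dE(u_n)\|_{H^{-1}}\to0$. It is bounded by the last identity.

\subsection{Bubble trees}

Let $\TT$ be a finite tree with root $0$, and write $v'$ for the parent of a vertex $v\ne0$. Put $\Si_0=\Si$ and $\Si_v=\hat\C$ for $v\neq0$. A \emph{bubble tree} consists of such a tree together with:
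\begin{itemize}
\item a point $q_v\in\Si_{v'}\setminus\{\infty\}$ for each $v\ne0$, these points being distinct for vertices with the same parent;
\item a critical point $\om_v$ of $E$ on each $\Si_v$, which is non-constant if $v\ne0$ has no children.
\end{itemize}
The points $q_v\in\Si_{v'}$ and $\infty\in\Si_v$ are the \emph{nodes}, and $\Si_v^*$ is $\Si_v$ with its nodes removed. The letter $\zeta$ denotes the standard coordinate on $\C$, and also a fixed holomorphic coordinate near each node of $\Si$.

Given small parameters $a_v\in\C$ and $\rho_v>0$ for $v\ne0$, we define inductively
\[
\iota_0=\mathrm{id},\qquad \iota_v(\zeta)=\iota_{v'}(q_v+a_v+\rho_v\zeta).
\]
When $(a,\rho)$ is small enough, the $\iota_v$ embed given compact subsets of the $\Si_v^*$ conformally and disjointly into $\Si$.

\begin{definition}
A sequence $u_n$ \emph{converges to the bubble tree} with parameters $(a_n,\rho_n)\to0$ if the corresponding maps $\iota_v^n$ satisfy
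\[
d(u_n\circ\iota_v^n)\to d\om_v\ \text{ in }L^2_{\rm loc}(\Si_v^*)\text{ for all }v,\qquad\text{and}\qquad\|u_n\|^2\to\sum_v\|\om_v\|^2 .
\]
\end{definition}

Two sequences that converge to the same tree with the same parameters differ by $o(1)$ in $\dot H^1$. The following form of the theorem of Brezis and Coron is derived in the appendix.

\begin{prop}\label{p:PS}
Every Palais--Smale sequence at level $\bar E$ has a subsequence that converges to a bubble tree. Its weak limit is $\om_0$, and $\bar E=\sum_vE(\om_v)\in E(\om_0)+\frac{4\pi}3\N_0$.
\end{prop}

\subsection{Definition of the adapted bubble trees}

We begin with the necks. For $0<t<1$ let $N_t=\{t\le|z|\le1\}$, and write $z=e^{s+i\theta}$, $w=t/z$ and $\varrho=\max(|z|,|w|)$. For $j,k\in\mathbb Z$ and $j_\pm=\max(\pm j,0)$ set
\[
e_{jk}=t^{j_-+k_-}z^j\bar z^k=t^{j_++k_+}w^{-j}\bar w^{-k},\qquad\text{so that}\quad |e_{jk}|=|z|^{j_++k_+}|w|^{j_-+k_-}\le \varrho^{|j|+|k|}.
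\]
We have $e_{jk}e_{j'k'}=t^me_{j+j',k+k'}$ for an integer $m\ge0$. The cross product of series $\sum A_{jk}e_{jk}$ therefore defines a bounded bilinear map on the coefficient space $\ell^1(\mathbb Z^2,\C^3)$, and this map is analytic in $t\in(-1,1)$.

Let $\XX$ be the real Banach space of coefficients of series
\[
U=bs+\sum_{(j,k)\ne(0,0)}U_{jk}e_{jk},\qquad\|U\|_\XX=|b|+\sum(1+|j|)(1+|k|)|U_{jk}|,
\]
with $b\in\R^3$ and $U_{kj}=\overline{U_{jk}}\in\C^3$. To $U$ we associate the $\ell^1$ series
\begin{equation}\label{eq:ABR}
A=\tfrac b2+\sum jU_{jk}e_{jk},\qquad B=\tfrac b2+\sum kU_{jk}e_{jk},\qquad R=iA\times B-\sum jk\,U_{jk}e_{jk}.
\end{equation}
On $N_t$ we have $A=z\partial_zU$ and $B=\bar z\partial_{\bar z}U$, so $U_s=A+B$ and $U_\theta=i(A-B)$. Hence
\begin{equation}\label{eq:R}
-\Delta U-\{U,U\}=4R\,ds\wedge d\theta .
\end{equation}
The coefficients $R_{jk}$ with $jk=0$ are the \emph{resonant} ones.

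For $m=0,1$ let $\WW^m$ be the space of maps $\phi:S^1\to\R^3$ of mean zero with $\sum|n|^m|\hat\phi(n)|<\infty$. The values of $U$ on $|z|=1$ and on $|w|=1$, minus their means, are elements $\phi^+$ and $\phi^-$ of $\WW^1$. We write $\Lambda^+=\partial U/\partial|z|$ and $\Lambda^-=\partial U/\partial|w|$ for the radial derivatives on these circles. By the two formulae for $e_{jk}$, all of these extend analytically to $t\in(-1,1)$. At $t=0$ the two formulae give maps $U^+(z)$ and $U^-(w)$ on punctured unit discs, where in $U^-$ we replace $s$ by $-\log|w|$.

\begin{lemma}\label{l:neck}
For small $t\in\R$ and small $\phi=(\phi^+,\phi^-)\in\WW^1\times\WW^1$ there is $U(t,\phi)\in\XX$, depending analytically on $(t,\phi)$, with boundary values $\phi$ and the following properties.
\begin{enumerate}
\item[(i)] $R_{jk}=0$ whenever $jk\ne0$, and $R_{00}=0$.
\item[(ii)] $\|U\|_\XX\le C\|\phi\|$ and $|b|\le C|t|\|\phi\|$.
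\item[(iii)] For $t=0$ the maps $U^\pm$ solve \eqref{eq:H} on the unit disc, with Lipschitz constant at most $C\|\phi\|$.
\item[(iv)] $\Lambda^\pm(t,\phi)-\Lambda^\pm(0,\phi)$ is an analytic map with values in $\WW^0$.
\end{enumerate}
\end{lemma}

Now fix a bubble tree. The kernel $K_v$ of $d^2E(\om_v)$ on $\dot H^1(\Si_v)$ is finite-dimensional and consists of smooth maps. We choose smooth $\R^3$-valued two-forms $\chi_l$, $l\in I_v$, with integral zero and compact support in $\Si_v^*$, such that the functionals $\xi\mapsto\int\chi_l\cdot\xi$ form a basis of $K_v^*$. This is possible because a map that is annihilated by all such forms is constant. We also write $\chi_l$ for the push-forward of $\chi_l$ to $\Si$ by $\iota_v$. By the Poincar\'e inequality on $\Si_v$, its $H^{-1}$ norm is bounded independently of $(a,\rho)$.

Next we choose cut-off functions $\beta_v$ on $\Si_{v'}$, equal to $1$ near $q_v$, whose supports avoid each other, the other nodes and the supports of the $\chi_l$. For small $a$,
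\[
\Phi_v^a(\zeta)=\zeta+\sum_{\nu'=v}a_\nu\beta_\nu(\zeta)
\]
defines a diffeomorphism of $\Si_v$. Let $\Delta_a$ be the Laplacian of the conformal structure pulled back by $\Phi_v^a$. Its coefficients are analytic in $a$, and $\Delta_a=\Delta$ outside the supports of the $d\beta_\nu$.

Only now do we choose a small $\delta>0$. For $v\ne0$ we use the coordinates $z=(\zeta-q_v)/\delta$ on $\Si_{v'}$ and $w=1/(\delta\zeta)$ on $\Si_v$, and call their unit discs $D_v^+\subset\Si_{v'}$ and $D_v^-\subset\Si_v$. We take $\delta$ so small that the discs of three times the size are disjoint and avoid the supports of all $\chi_l$ and $d\beta_\nu$. Let $\Omega_v$ be $\Si_v$ with all its discs $D^\pm_\nu$ removed. Our parameters are
\[
p=(a,y,\sigma),\qquad a_v\in\C,\quad y_l\in\R,\quad\sigma_v\in\R,\qquad\text{and we set}\quad t_v=\sigma_v^2,\quad\rho_v=\delta^2t_v .
\]

\begin{lemma}\label{l:glue}
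For each small $\delta$ there are a ball $P$ centred at $p=0$ and analytic maps $p\mapsto h_v\in W^{1,\infty}(\Si_v)/\R^3$ and $p\mapsto c=(c_l)$, even in each $\sigma_\nu$, with $h_v(0)=\om_v$ and $c(0)=0$, such that the following hold.
\begin{enumerate}
\item[(i)] $-\Delta_ah_v-\{h_v,h_v\}=\sum_{l\in I_v}c_l\chi_l$ in $\Omega_v$, and $\int\chi_l\cdot(h_v-\om_v)=y_l$ for $l\in I_v$.
\item[(ii)] The boundary values $\phi_v\in\WW^1\times\WW^1$ of $h_{v'}$ on $\partial D_v^+$ and of $h_v$ on $\partial D_v^-$ are analytic in $p$, and $\|\phi_v\|\le C\delta$ with $C$ independent of $\delta$.
\item[(iii)] Inside $D_v^\pm$ these maps agree with $U^\pm(0,\phi_v)$ up to constants. They are $C^1$ up to $\partial D_v^\pm$ from the outside, with exterior radial derivatives $\Lambda^\pm(t_v,\phi_v)$.
\end{enumerate}
\end{lemma}

Let $P_+=\{p\in P:\sigma_v>0\text{ for all }v\}$. For $p\in P_+$ the surface $\Si$ is the union of the sets $\Psi_v(\Omega_v)$, where $\Psi_v=\iota_v\circ\Phi_v^a$, and of the necks
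\[
\{\iota_{v'}(q_v+a_v+\delta z):z\in N_{t_v}\},\qquad v\ne0 .
\]
The choice $\rho_v=\delta^2t_v$ makes $t_v/z$ agree with the coordinate $w$ on $\Si_v$. We define the \emph{adapted bubble tree} $\zz(p)$ to be $h_v\circ\Psi_v^{-1}$ on $\Psi_v(\Omega_v)$ and $U(t_v,\phi_v)$ on the necks, adding constants on the pieces to make it continuous. This can be done because $\TT$ is a tree. We set $\ZZ=\{\zz(p):p\in P_+\}$.

The radial derivatives match by Lemma \ref{l:glue}(iii). Hence $\Delta\zz$ is bounded, $\zz\in W^{2,4}(\Si)$, and
\begin{equation}\label{eq:dEz}
dE(\zz(p))=\sum_lc_l(p)\chi_l+4\sum_{v\ne0}R_v\,ds\wedge d\theta ,
\end{equation}
where $R_v$ is given by \eqref{eq:ABR} on the neck of $v$ and vanishes elsewhere. By Lemma \ref{l:neck}(ii), on each neck
\begin{equation}\label{eq:decay}
|A|+|B|\le C\delta\varrho .
\end{equation}
So $\ZZ$ is bounded in $\dot H^1$, and the part of a neck where $\varrho\le\eta$ carries Dirichlet integral $O(\eta^2)$. With Lemma \ref{l:glue}(iii) this shows that $\zz(p_n)$ converges to the given bubble tree, with parameters $(a_n,\rho_n)$, whenever $p_n\to0$ in $P_+$.

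\subsection{Proof of Theorems \ref{t:gap}, \ref{t:main} and \ref{t:weak}}

We need three further lemmas, which are proved in Sections \ref{s:analysis} and \ref{s:hol}. We shrink $P$ when necessary. The first lemma controls the resonant terms.

\begin{lemma}\label{l:res}
There is $C_1$, independent of $\delta$, such that for all small $\delta$ and all $p\in P_+$
\[
\Big\|dE(\zz(p))-\sum_lc_l(p)\chi_l\Big\|_{H^{-1}}\le C_1\delta\,|c(p)| .
\]
In particular $\|dE(\zz(p))\|_{H^{-1}}\le C|c(p)|$.
\end{lemma}

The second concerns the second variation. Its statement does not involve $\delta$.

\begin{lemma}\label{l:linear}
Let $u_n$ converge to the bubble tree, and let $\chi_l^n$ be the push-forwards of the $\chi_l$ by the maps $\iota_v^n$. There is $C_0$ such that for all large $n$, all vectors $c$ and all $\xi\in\dot H^1$ with $\int\chi_l^n\cdot\xi=0$ for every $l$,
\[
\|\xi\|+|c|\le C_0\Big\|d^2E(u_n)[\xi,\cdot]+\sum_lc_l\chi_l^n\Big\|_{H^{-1}} .
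\]
\end{lemma}

The third provides the analytic majorant. From here on constants may depend on $\delta$.

\begin{lemma}\label{l:var}
The map $\zz:P_+\to L^2$ is Lipschitz. The function $f=E\circ\zz$ is differentiable on $P_+$, and there is an analytic $G:P\to[0,\infty)$, even in each $\sigma_v$ and with $G(0)=0$, such that for $p\in P_+$
\[
|\nabla f(p)|\le C\sqrt{G(p)}\qquad\text{and}\qquad\sqrt{G(p)}\le C\big(|c(p)|+\|u-\zz(p)\|+\|dE(u)\|_{L^2}\big),
\]
the latter for every $u\in\dot H^1$ with $\|u-\zz(p)\|\le1$.
\end{lemma}

As $P_+$ is convex, $f$ is Lipschitz. We extend it to $P$ as a Lipschitz function that is even in each $\sigma_v$. Then $|\nabla f|\le C\sqrt G$ almost everywhere in $P$.

\begin{prop}\label{p:approx}
Let $u_n$ be a Palais--Smale sequence at level $\bar E$ that converges to the bubble tree, and let $\delta$ be small enough. Then $f(0)=\bar E$, and there are $p_n\to0$ in $P_+$ such that for large $n$
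\[
\|u_n-\zz(p_n)\|+|c(p_n)|\le C\|dE(u_n)\|_{H^{-1}},\qquad|E(u_n)-f(p_n)|\le C\|dE(u_n)\|_{H^{-1}}^2 .
\]
\end{prop}

\begin{proof}
Fix $\delta$ with $C_0C_1\delta\le\frac12$. Let $(a_n,\rho_n)$ be the parameters of the convergence. Define $p_n=(a_n,y_n,\sigma_n)$ by $\sigma_{n,v}=\sqrt{\rho_{n,v}}/\delta$ and $y_{n,l}=\int\chi_l\cdot(u_n\circ\iota_v^n-\om_v)$ for $l\in I_v$. Then $p_n\to0$, so $\xi_n=u_n-\zz(p_n)\to0$ in $\dot H^1$. By Lemma \ref{l:glue}(i), $\int\chi_l^n\cdot\xi_n=0$ for all $l$. As $E$ is cubic,
\[
d^2E(u_n)[\xi_n,\cdot]+\sum c_l(p_n)\chi_l^n=dE(u_n)-\Big(dE(\zz(p_n))-\sum c_l(p_n)\chi_l^n\Big)-T(\xi_n,\xi_n,\cdot).
\]
Lemmas \ref{l:res} and \ref{l:linear} give
\[
\|\xi_n\|+|c(p_n)|\le C_0\|dE(u_n)\|_{H^{-1}}+\tfrac12|c(p_n)|+C\|\xi_n\|^2 ,
\]
and the first estimate follows by absorption. The second follows from $f(p_n)=E(u_n)-dE(u_n)[\xi_n]+O(\|\xi_n\|^2)$. Letting $n\to\infty$ gives $f(0)=\bar E$.
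\end{proof}

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:gap}]
If Theorem \ref{t:main} fails, there are $u_n$ such that $\tau_n=\|dE(u_n)\|_{L^2}$ satisfies
\begin{equation}\label{eq:contra}
n\tau_n^{1+1/n}<|E(u_n)-\bar E|<1/n .
\end{equation}
Then $\tau_n\to0$. As $\|dE(u_n)\|_{H^{-1}}\le C\tau_n$, this is a Palais--Smale sequence, and a subsequence converges to a bubble tree. Proposition \ref{p:approx} and Lemma \ref{l:var} give $\sqrt{G(p_n)}\le C\tau_n$. By Proposition \ref{p:abstract}(ii),
\[
|E(u_n)-\bar E|\le|E(u_n)-f(p_n)|+|f(p_n)-f(0)|\le C\tau_n^2+C\tau_n^{1+\alpha}
\]
with $C$ and $\alpha\in(0,1)$ independent of $n$. This contradicts \eqref{eq:contra} for large $n$.

By Theorem \ref{t:main}, no critical value lies in $\{0<|E-\bar E|<\eps\}$. So no real number is an accumulation point of critical values, which is Theorem \ref{t:gap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:weak}]
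Suppose that $u_n$ violates the claim for $\eps=\alpha=1/n$ and $C=n$. It is a Palais--Smale sequence, so we may assume that it converges to a bubble tree. Put $\tau_n=\|dE(u_n)\|_{H^{-1}}$. It suffices to prove the estimates for large $n$ with some fixed $\alpha$ and $C$.

Extend $\zz$ to $\overline{P_+}$ as a Lipschitz map into $L^2$. Let $p'\in P\cap\overline{P_+}$ be a zero of $c$. If $p^k\to p'$ with $p^k\in P_+$, then $\zz(p^k)$ is a Palais--Smale sequence at level $f(p')$ by Lemma \ref{l:res}, and its weak limit is $\zz(p')$. By Proposition \ref{p:PS}, $\zz(p')\in\mathcal C(f(p'))$. In particular $f(p')$ is the sum of a critical value and an element of $\frac{4\pi}3\N_0$. By Theorem \ref{t:gap}, and since critical values are non-negative, such sums have no finite accumulation point. As $f$ is continuous, $f(p')=\bar E$ whenever $p'$ is close to $0$.

Apply Proposition \ref{p:abstract}(i) to $|c|^2$ and use Proposition \ref{p:approx}. We get zeros $p_n'$ of $c$ with $|p_n-p_n'|\le C\tau_n^\alpha$, and by evenness we may take $p_n'\in\overline{P_+}$. Thus $f(p_n')=\bar E$ and $\zz(p_n')\in\mathcal C(\bar E)$ for large $n$. Since $f$ and $\zz$ are Lipschitz,
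\[
|E(u_n)-\bar E|+\|u_n-\zz(p_n')\|_{L^2}\le C\tau_n+C|p_n-p_n'|\le C\tau_n^\alpha .
\]

Finally suppose that $\bar E$ is not a critical value. Then $p_n'\notin P_+$, as otherwise $\zz(p_n')$ would be a critical point of energy $\bar E$. Along a subsequence there is hence a vertex $v\ne0$ with $\sigma_{n,v}\le C\tau_n^\alpha$. The circle $|z|=\sigma_{n,v}$ in the neck of $v$ bounds a disc of radius at most $C\sigma_{n,v}$. Let $\nu$ be a vertex without children that equals $v$ or descends from it. The disc contains the image under $\iota_\nu^n$ of any given compact subset of $\Si_\nu^*$ once $n$ is large. As $\|\om_\nu\|^2\ge8\pi$, we conclude that $r(u_n)\le C\tau_n^\alpha$.
\end{proof}

\section{Consequences for the Wente energy and the gradient flow}\label{s:cons}

For functions $f_1,f_2\in\dot H^1(\Si,\R)$ let $\varphi$ solve $-\Delta\varphi=df_1\wedge df_2$, and let $W=\|f_1\|^2\|f_2\|^2/\|\varphi\|^2$ be the Wente energy. Suppose that $\Si$ has positive genus, $\|f_1\|=\|f_2\|=1$ and $W<\infty$. By \cite[Lemma 4.1]{MRS}, the map $u=\frac12W^{1/2}(f_1,f_2,\varphi/\|\varphi\|)$ satisfies $W=8E(u)$ and $dE(u)[\psi]=\frac14W^{-1/2}dW[\psi^1,\psi^2]$. Theorem \ref{t:main} therefore gives the following, which \cite{MRS} obtain near the infimum of $W$.

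\begin{corollary}
Let $\Si$ have positive genus and let $\bar W>0$. There are $\eps,\alpha,C>0$ such that $|W-\bar W|\le C\|dW\|_{L^2}^{1+\alpha}$ for all pairs with $\|f_1\|=\|f_2\|=1$ and $|W-\bar W|<\eps$. In particular $\bar W$ is not an accumulation point of critical values of $W$.
\end{corollary}

The next result holds whatever bubbling takes place at infinite time.

\begin{corollary}
Let $u:\Si\times[0,\infty)\to\R^3$ be a smooth solution of the $L^2$ gradient flow of $E$ along which $E$ is bounded below. Then there are a critical point $u_\infty$ and $\beta>0$ such that $\|u(t)-u_\infty\|_{L^2}\le Ct^{-\beta}$ for large $t$.
\end{corollary}

\begin{proof}
Let $\bar E=\lim_{t\to\infty}E(u(t))$ and $e=E(u)-\bar E\geq 0$. We may assume that $e>0$ for all $t$, and that $\alpha<1$ in Theorem \ref{t:main}. We have $-e'=\|\partial_tu\|_{L^2}^2$, and $e^{1/(1+\alpha)}\le C\|\partial_tu\|_{L^2}$ for large $t$. Hence $e\le Ct^{-(1+\alpha)/(1-\alpha)}$ and $\|\partial_tu\|_{L^2}\le-C(e^{\alpha/(1+\alpha)})'$. Integrating gives convergence in $L^2$ with $\beta=\alpha/(1-\alpha)$. The limit is critical because $u(t_n)$ is a Palais--Smale sequence for suitable $t_n\to\infty$.
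\end{proof}

\section{Analysis of the $H$-energy on $\ZZ$}\label{s:analysis}

\subsection{Construction of the necks}

\begin{proof}[Proof of Lemma \ref{l:neck}]
For every $U\in\XX$ and every $t$,
\[
R_{00}=-i\sum jk\,t^{|j|+|k|}\,U_{jk}\times U_{-j,-k}=0,
\]
because the summand changes sign under $(j,k)\mapsto(-j,-k)$. Consider the flux
\[
F(s)=\frac1{2\pi}\int_0^{2\pi}(U_s+U\times U_\theta)\,d\theta ,
\]
which does not change if a constant is added to $U$. Since $\partial_s(U\times U_\theta)-\partial_\theta(U\times U_s)=2U_s\times U_\theta$, equation \eqref{eq:R} gives $F'=-\frac2\pi\int R\,d\theta$. Only the terms with $j=k$ contribute to this integral. So $F$ is constant if $R_{jk}=0$ for all $jk\ne0$.

The map
\[
(t,U)\longmapsto\big((R_{jk})_{jk\ne0},\ \phi^+,\ \phi^-,\ F(0)\big)\in\ell^1\times\WW^1\times\WW^1\times\R^3
\]
is analytic, where $\ell^1$ denotes the real space of sequences with $R_{kj}=\overline{R_{jk}}$. Its derivative with respect to $U$ at $(0,0)$ is
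\[
U\longmapsto\Big((-jkU_{jk})_{jk\neq0},\ \sum_{\substack{j,k\ge0\\ j\ne k}}U_{jk}z^j\bar z^k,\ \sum_{\substack{j,k\le0\\ j\ne k}}U_{jk}w^{-j}\bar w^{-k},\ b+\sum_{j\ge1}2jU_{jj}\Big),
\]
with $|z|=|w|=1$. This is an isomorphism. Indeed, the first entry determines the $U_{jk}$ with $jk\ne0$, with the right bound since $(1+|j|)(1+|k|)\le4|jk|$. The next two entries then determine the remaining $U_{jk}$, and the last determines $b$.

The analytic implicit function theorem gives $U(t,\phi)$ with boundary values $\phi$, property (i) and $F(0)=0$. By uniqueness $U(t,0)=0$, so $\|U\|_\XX\le C\|\phi\|$.

Let $t=0$. Then $U^+=bs+\sum_{j,k\ge0}U_{jk}z^j\bar z^k$ still satisfies \eqref{eq:R}. Its flux thus vanishes identically. The flux also tends to $b$ as $s\to-\infty$, so $b=0$. Since $b$ is analytic and vanishes when $t=0$ and when $\phi=0$, we obtain (ii).

For $U^+$, all terms of $A$ now have $j\ge1$, $k\geq0$, and all terms of $B$ have $j\geq0$, $k\ge1$. Hence $R$ has no resonant terms and vanishes on the disc. Moreover $|\partial_zU^+|\le\|U\|_\XX$. The same argument applies to $U^-$, which proves (iii).

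For $t>0$ the flux vanishes on both boundary circles. So the mean of $\Lambda^\pm$ is minus the mean of $\phi^\pm\times(\phi^\pm)'$, the derivative being taken with respect to $\arg z$ and $\arg w$ respectively. By analyticity this holds for all small $t$. This mean is independent of $t$, and (iv) follows.
\end{proof}

\subsection{Matching the necks with the components}

\begin{proof}[Proof of Lemma \ref{l:glue}]
Let $D$ run through the discs $D_\nu^\pm$ that lie in $\Si_v$, and write the coordinate of each as $e^{s+i\theta}$. Let $Z_v$ be the Banach space of distributions
\[
\eta+\sum_D\psi_D\,d\theta|_{\partial D},
\]
where $\eta$ is an $\R^3$-valued two-form of class $L^4$ with integral zero and $\psi_D\in\WW^0$. Let $Y_v$ be the space of maps, modulo constants, with $-\Delta h\in Z_v$, normed so that $-\Delta:Y_v\to Z_v$ is an isometry.

The equation $-\Delta h=\psi\,d\theta|_{s=0}$ is solved by $\sum_{n\ne0}\frac{\hat\psi(n)}{2|n|}e^{-|n||s|+in\theta}$. This function is $C^1$ up to the circle from either side, its boundary values lie in $\WW^1$, and its Dirichlet norm is comparable to $\|\psi\|_{H^{-1/2}}$. Every $h\in Y_v$ is a sum of cut-offs of such functions and of a map in $W^{2,4}$. The traces of the latter lie in $H^{5/3}(S^1)$, and so in $\WW^1$ once their means are subtracted. Consequently:
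\begin{itemize}
\item $Y_v$ embeds in $W^{1,\infty}$, and taking boundary values is a bounded map to $\WW^1$;
\item $Y_v$ embeds compactly in $H^1$, and so by interpolation in $W^{1,4}$;
\item $\psi_D$ is the interior minus the exterior value of $\partial_sh$ on $\partial D$;
\item $\Delta_a:Y_v\to Z_v$ is bounded and analytic in $a$.
\end{itemize}

For $D=D_\nu^\pm$ put $\psi_D=\Lambda^\pm(0,\phi_\nu)-\Lambda^\pm(t_\nu,\phi_\nu)$, where $\phi_\nu$ denotes the boundary values of $(h_{\nu'},h_\nu)$. The $\om_v$ are smooth, so their boundary values have norm at most $C\delta$. Thus $\psi_D$ is defined near $h=\om$ if $\delta$ is small. We solve, for all $v$ simultaneously,
\begin{equation}\label{eq:system}
-\Delta_ah_v-\{h_v,h_v\}=\sum_{l\in I_v}c_l\chi_l+\sum_D\psi_D\,d\theta|_{\partial D},\qquad\int\chi_l\cdot(h_v-\om_v)=y_l .
\end{equation}
By Lemma \ref{l:neck}(iv) this system is analytic in $(a,y,t,h,c)$. For $(a,y,t)=0$ the $\psi_D$ vanish identically and $(h,c)=(\om,0)$ is a solution. The linearisation in $(h,c)$ at this solution is the direct sum of the maps
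\[
Y_v\times\R^{I_v}\ni(\xi,c)\longmapsto\Big(-\Delta\xi-2\{\om_v,\xi\}-\sum c_l\chi_l,\ \big(\textstyle\int\chi_l\cdot\xi\big)_l\Big)\in Z_v\times\R^{I_v}.
\]
These are Fredholm of index zero, by the compact embedding. They are also injective. If $(\xi,c)$ is in the kernel, testing the first entry with $K_v$ gives $c=0$. Then $\xi\in K_v$, and the second entry gives $\xi=0$. The analytic implicit function theorem yields $h_v$ and $c$, and (i) and (ii) hold if $P$ is small.

Inside a disc $D$ both $h_v$ and the relevant map $U^\pm$ solve \eqref{eq:H}. Their gradients in the coordinate of $D$ are at most $C\delta$, again for small $P$. After adding a constant, their difference $\xi$ vanishes on $\partial D$ and satisfies $-\Delta\xi=\{h_v+U^\pm,\xi\}$. Testing with $\xi$ and using the Poincar\'e inequality gives $\|\xi\|^2\le C\delta\|\xi\|^2$, so $\xi=0$. The interior radial derivative is therefore $\Lambda^\pm(0,\phi_\nu)$. By \eqref{eq:system}, the exterior one is $\Lambda^\pm(t_\nu,\phi_\nu)$.
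\end{proof}

\subsection{Invertibility of the second variation}

Smooth maps $\psi$ on $\Si_v$ that are constant near each node are dense in $\dot H^1(\Si_v)$. For such a map and large $n$, we extend $\psi\circ(\iota_v^n)^{-1}$ by constants to a map $\psi^n$ on $\Si$ with $\|\psi^n\|=\|\psi\|$. This is possible because every neck separates $\Si$.

\begin{proof}[Proof of Lemma \ref{l:linear}]
If the claim fails, then along a subsequence there are admissible $\xi_n$ and $c^n$ with $\|\xi_n\|+|c^n|=1$ and
\begin{equation}\label{eq:lin}
d^2E(u_n)[\xi_n,\cdot]+\sum c^n_l\chi_l^n\to0\quad\text{in }H^{-1}.
\end{equation}
We may assume that $c^n\to c$. We may also assume that, after subtracting constants, $\xi_n\circ\iota_v^n$ converges to some $\xi_v$, weakly in $H^1_{\rm loc}(\Si_v^*)$ and strongly in $L^2_{\rm loc}$. The limit has finite Dirichlet integral, so $\xi_v\in\dot H^1(\Si_v)$. Also $\int\chi_l\cdot\xi_v=0$ for $l\in I_v$.

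Test \eqref{eq:lin} with a map $\psi^n$ as above. The forms $\chi_l^n$ with $l\notin I_v$ do not contribute, since $\psi^n$ is constant on their supports. In $T(u_n,\xi_n,\psi^n)=\int u_n\cdot\{\xi_n,\psi^n\}$ the integrand is supported in the image of a fixed compact subset of $\Si_v^*$. There $u_n\circ\iota_v^n$ converges in $L^2$ to $\om_v$, up to constants. Hence
\[
d^2E(\om_v)[\xi_v,\cdot]+\sum_{l\in I_v}c_l\chi_l=0 .
\]
As in the previous proof, this forces $c=0$ and $\xi_v=0$ for all $v$.

Testing \eqref{eq:lin} with $\xi_n$ now gives $\|\xi_n\|^2=2T(u_n,\xi_n,\xi_n)+o(1)$. Given $\eta>0$, choose $\psi_v$ as above with $\sum_v\|\om_v-\psi_v\|^2\le\eta^2$. Then $\limsup\|u_n-\sum_v\psi_v^n\|\le\eta$. Moreover $T(\psi_v^n,\xi_n,\xi_n)=\int\xi_n\cdot\{\psi_v^n,\xi_n\}\to0$, because $\xi_v$ is constant. Wente's inequality gives $\limsup\|\xi_n\|^2\le C\eta$. So $\|\xi_n\|+|c^n|\to0$, a contradiction.
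\end{proof}

\subsection{Variation of the energy along $\ZZ$}

Let $X$ be a smooth vector field on $\Si$. Pulling back the metric by the flow of $X$ changes the Dirichlet energy of $u$ at the rate
\[
\St(u,X)=\int\Big(\tfrac12|\nabla u|^2\,\partial_iX^i-\partial_iu\cdot\partial_ju\;\partial_iX^j\Big)dx ,
\]
written in isothermal coordinates. The integrand is conformally invariant and vanishes where $X$ is holomorphic. We claim that
\begin{equation}\label{eq:stress}
|\St(u,X)|\le\|X\|_{L^\infty}\|u\|\,\|dE(u)\|_{L^2}.
\end{equation}
We may assume that $dE(u)\in L^2$. Then $u$ locally solves $-\Delta u=\Omega\cdot\nabla u+\eta$, with $\Omega\in L^2$ antisymmetric and $\eta\in L^2$. By \cite[Theorem 1.1]{ST}, $H^1$ solutions of such equations lie in $W^{2,q}_{\rm loc}$ for all $q<2$. Hence $\nabla u\in L^4$ and so $u\in H^2$. As $\{u,u\}\cdot du(X)=0$ pointwise, integration by parts gives $\St(u,X)=-dE(u)[du(X)]$, and \eqref{eq:stress} follows.

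\begin{proof}[Proof of Lemma \ref{l:var}]
Fix a smooth function $\kappa$ with $\kappa=1$ on $(-\infty,-1]$ and $\kappa=0$ on $[1,\infty)$. Let $p\in P_+$. For $\tilde p$ near $p$ we define a diffeomorphism $\Theta$ of $\Si$ that maps the pieces belonging to $p$ onto those belonging to $\tilde p$. On $\Psi_v(\Omega_v)$ it is $\tilde\Psi_v\circ\Psi_v^{-1}$. On the neck of $v$ it is given in the two sets of neck coordinates by
\[
(s,\theta)\longmapsto\big(s+\kappa(s-\log\sigma_v)\log(\tilde t_v/t_v),\ \theta\big).
\]
This preserves $z$ near the outer end and $w$ near the inner end, so $\Theta$ is smooth.

For a real coordinate $p_i$ of $P$, let $X_i$ and $\dot\zz_i$ be the derivatives of $\Theta$ and of $\zz(\tilde p)\circ\Theta\in\dot H^1$ with respect to $\tilde p_i$ at $\tilde p=p$. The second derivative exists by the termwise formulae in Step 1. As $T$ is invariant under $\Theta$,
\begin{equation}\label{eq:df}
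\partial_if=dE(\zz)[\dot\zz_i]+S_i,\qquad S_i:=\St(\zz,X_i),\qquad\text{and}\qquad\partial_i\zz=\dot\zz_i-d\zz(X_i)\ \text{ in }L^2 .
\end{equation}

\emph{Step 1: $\|\dot\zz_i\|\le C$.} On the pieces $\Psi_v(\Omega_v)$ this follows from the analyticity of $h_v$. On the neck of $v$, differentiating the coefficients of $U$ contributes at most
\[
C\|\partial_iU\|_\XX+C|\partial_ib|\,|\log t_v|^{1/2}.
\]
This is bounded, because $b$ is analytic and divisible by $\sigma_v^2$. If $p_i=\sigma_v$, differentiating $s$ and the $e_{jk}$ contributes in addition
\[
\frac2{\sigma_v}\Big(\kappa b+\sum\big[(1-\kappa)(j_-+k_-)+\kappa(j_++k_+)\big]U_{jk}e_{jk}\Big),\qquad\kappa=\kappa(s-\log\sigma_v).
\]
Where $\kappa\ne1$ we have $|w|\le e\sigma_v\le\frac12$, and hence $(j_-+k_-)|e_{jk}|\le|w|$. Similarly $(j_++k_+)|e_{jk}|\le|z|$ where $\kappa\ne0$. So the gradient of this expression with respect to $(s,\theta)$ is at most $C\sigma_v^{-1}\min(|z|,|w|)$. This is bounded in $L^2(ds\,d\theta)$.

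\emph{Step 2: the terms $S_i$.} We show that $\|X_i\|_{L^\infty}\le C$, that $S_i^2$ extends to an analytic function on $P$ which is even in each $\sigma_\nu$ and vanishes at $0$, and that
\begin{equation}\label{eq:Si}
|S_i|\le C\tau,\qquad\tau:=\|u-\zz\|+\|dE(u)\|_{L^2},\qquad\text{whenever }\|u-\zz\|\le1 .
\end{equation}
If $p_i=y_l$, then $X_i=0$ and there is nothing to prove.

Let $p_i$ be the real or imaginary part of $a_v$. In the chart $\iota_{v'}$ the field $X_i$ is $\beta_v\circ(\Phi^a_{v'})^{-1}$ times $\partial_{x_1}$ or $\partial_{x_2}$. So $X_i$ is bounded on $\Si$, and its first derivatives in this chart are bounded. Thus $|\St(\zz,X_i)-\St(u,X_i)|\le C\|u-\zz\|$, and \eqref{eq:Si} follows from \eqref{eq:stress}. Furthermore $S_i$ is the integral over the support of $d\beta_v$ of a quadratic form in $dh_{v'}$, with coefficients analytic in $a$. It is therefore analytic and even in each $\sigma_\nu$. It vanishes at $p=0$ by \eqref{eq:stress}, applied to the critical point $\om_{v'}$.

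Let $p_i=\sigma_v$. Then $X_i=2\sigma_v^{-1}\kappa(s-\log\sigma_v)\partial_s$ on the neck of $v$. It continues as a dilation field on the disc enclosed by this neck, and vanishes elsewhere. Its support lies in a disc of radius $C\sigma_v$, so $X_i$ is bounded. We have
\[
\St(u,X_i)=\frac1{\sigma_v}\int\kappa'(s-\log\sigma_v)\big(|u_\theta|^2-|u_s|^2\big)\,ds\,d\theta .
\]
For $s=\log\sigma_v+s'$ with $|s'|\le1$ we have $e_{jk}=\sigma_v^{|j|+|k|}e^{(j+k)s'+i(j-k)\theta}$. On this fixed cylinder $\nabla U$ is therefore analytic in $p\in P$, and it vanishes for $\sigma_v=0$. Changing the sign of $\sigma_v$ amounts to replacing $\theta$ by $\theta+\pi$. Hence $S_i$ is analytic, odd in $\sigma_v$ and even in the other $\sigma_\nu$, and
\[
|S_i|\le C\sigma_v .
\]
Since $|\nabla U|\le C\sigma_v$ on the cylinder, \eqref{eq:stress} also gives
\[
|S_i|\le|\St(u,X_i)|+C\sigma_v^{-1}\big(\sigma_v+\|u-\zz\|\big)\|u-\zz\|\le C\tau+C\tau^2/\sigma_v .
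\]
We use the first bound if $\sigma_v\le\tau$ and the second otherwise, and obtain \eqref{eq:Si}.

\emph{Step 3.} Set $G=|c|^2+\sum_iS_i^2$. By \eqref{eq:df}, Step 1 and Lemma \ref{l:res}, we have $|\nabla f|\le C\sqrt G$. The upper bound on $G$ follows from \eqref{eq:Si}. Finally \eqref{eq:df} shows that $\partial_i\zz$ is bounded in $L^2$ modulo constants, so $\zz$ is Lipschitz on the convex set $P_+$.
\end{proof}

\section{Analysis of the resonant terms using holonomy}\label{s:hol}

It remains to prove Lemma \ref{l:res}. In this section constants are independent of $\delta$.

For $Y\in\C^3$ let $\hat Y$ be the matrix of $Y\times\cdot$, so that $[\hat Y,\hat Y']=\widehat{Y\times Y'}$. Parallel transport for a connection $d+\mathcal A$ solves $\Pi'+\mathcal A(\dot\gamma)\Pi=0$. We recall a standard fact. Along a family of loops with fixed base point, the logarithmic derivative of the holonomy is an integral of the curvature $d\mathcal A+\mathcal A\wedge\mathcal A$, conjugated by parallel transports. So the holonomy $M$ around the boundary of a disc satisfies
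\begin{equation}\label{eq:stokes}
|M-I|\le C\int|d\mathcal A+\mathcal A\wedge\mathcal A| ,
\end{equation}
where $C$ depends only on a bound for the parallel transports and their inverses. For $\mathfrak{so}(3)$-valued connections these are orthogonal, so $C$ is universal however large $\mathcal A$ is. The estimate then extends to $\mathcal A\in W^{1,4}$ by approximation.

\begin{proof}[Proof of Lemma \ref{l:res}]
Let $\zz=\zz(p)$ and let $m=\int_\Si|dE(\zz)|$ be the total mass of the two-form \eqref{eq:dEz}. Fix a neck, and a value of $s$ in its interior.

\emph{Step 1: the holonomy around the neck.} For $\mu\in\C\setminus\{0\}$ consider on $\Si$ the connection form
\[
\mathcal A_\mu=i(\mu^{-1}-1)\,\widehat{\partial\zz}-i(\mu-1)\,\widehat{\bar\partial\zz}.
\]
In a holomorphic coordinate $\zeta$ its curvature is
\[
(2-\mu-\mu^{-1})\big(i\zz_{\zeta\bar\zeta}+\zz_\zeta\times\zz_{\bar\zeta}\big)^{\wedge}\,d\zeta\wedge d\bar\zeta=-\tfrac12(2-\mu-\mu^{-1})\,\widehat{dE(\zz)} .
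\]
If $|\mu|=1$, then $\mathcal A_\mu$ takes values in $\mathfrak{so}(3)$ and $2-\mu-\mu^{-1}=|\mu-1|^2$. The circle $\{|z|=e^s\}$ bounds a disc in $\Si$. By \eqref{eq:stokes}, the holonomy $M(\mu)$ around it, based at any of its points, satisfies
\begin{equation}\label{eq:M}
|M(\mu)-I|\le C|\mu-1|^2m\qquad\text{for }|\mu|=1 .
\end{equation}
On this circle $\mathcal A_\mu=\big((1-\mu^{-1})\hat A+(1-\mu)\hat B\big)d\theta$.

\emph{Step 2: passing to a torus.} We now treat $z$ and $\bar z$ as independent variables. Substituting
\[
e_{jk}=t^{j_-+k_-}e^{(j+k)s}e^{ij\theta_1-ik\theta_2}
\]
turns the series $A$, $B$, $R$ into smooth functions on the torus $(\R/2\pi\mathbb Z)^2$, whose diagonal is the original circle. The substitution respects products. Also $\partial_{\theta_1}B=-\partial_{\theta_2}A=i\sum jkU_{jk}e_{jk}$, so \eqref{eq:ABR} gives
\begin{equation}\label{eq:torus}
\partial_{\theta_1}B+A\times B=-iR,\qquad\partial_{\theta_2}A+B\times A=iR .
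\end{equation}
Let $\mathfrak a=\sup(|A|+|B|)$ and $\mathfrak r=\sup|R|$, taken over the torus. The termwise bound behind \eqref{eq:decay} gives $\mathfrak a\le C\delta\varrho$, so we may assume $\mathfrak a\le1$. By Lemma \ref{l:neck}(i) and $R_{kj}=\overline{R_{jk}}$,
\begin{equation}\label{eq:split}
R(\theta_1,\theta_2)=R_1(\theta_1)+\overline{R_1(\theta_2)},\qquad R_1=\sum_{j\ne0}R_{j0}e_{j0},
\end{equation}
and $R_1$ has mean zero.

The form $(1-\mu^{-1})\hat A\,d\theta_1+(1-\mu)\hat B\,d\theta_2$ extends $\mathcal A_\mu$ from the diagonal to the torus. By \eqref{eq:torus} its curvature is $-i(2-\mu-\mu^{-1})\hat R\,d\theta_1\wedge d\theta_2$. Fix a base point $(\theta,\theta)$, and let $M_1(\mu)$ and $M_2(\mu)$ be the holonomies around the $\theta_1$-circle and the $\theta_2$-circle through it. Apply \eqref{eq:stokes} to the triangle with vertices $(\theta,\theta)$, $(\theta+2\pi,\theta)$ and $(\theta+2\pi,\theta+2\pi)$. For $|\mu|=1$ the connection form is bounded, and we obtain $|M-M_2M_1|\le C|\mu-1|^2\mathfrak r$. With \eqref{eq:M} this gives
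\begin{equation}\label{eq:M12}
|M_2(\mu)-M_1(\mu)^{-1}|\le C|\mu-1|^2(m+\mathfrak r)\qquad\text{for }|\mu|=1 .
\end{equation}

\emph{Step 3: separating the two holonomies.} The matrix $M_2$ is an entire function of $\mu$, the matrix $M_1^{-1}$ is an entire function of $\mu^{-1}$, and both equal $I$ at $\mu=1$. Thus $(M_2-I)/(\mu-1)$ is entire, and its mean over the unit circle is $I-M_2(0)$. The function $(M_1^{-1}-I)/(\mu-1)$ is holomorphic on $\hat\C\setminus\{0\}$ and vanishes at $\infty$, so its mean is zero. Dividing \eqref{eq:M12} by $|\mu-1|$ and averaging, we find
\begin{equation}\label{eq:M2}
|M_2(0)-I|\le C(m+\mathfrak r).
\end{equation}

\emph{Step 4: recovering $R$.} Let $\Pi(\theta_2)$ solve $\Pi'+\hat B(\theta,\theta_2)\Pi=0$ with $\Pi(\theta)=I$. Then $\Pi(\theta+2\pi)=M_2(0)$ and $|\Pi^{-1}-I|\le C\mathfrak a$. The second identity in \eqref{eq:torus} says that $\partial_{\theta_2}(\Pi^{-1}A)=i\Pi^{-1}R$. As $A$ is periodic, integration and \eqref{eq:split} give
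\[
\big(M_2(0)^{-1}-I\big)A(\theta,\theta)=i\int_\theta^{\theta+2\pi}\Pi^{-1}R\,d\theta_2=2\pi i\,R_1(\theta)+O(\mathfrak a\,\mathfrak r).
\]
By \eqref{eq:M2}, $|R_1(\theta)|\le C\mathfrak a(m+\mathfrak r)$. Since $\theta$ was arbitrary, \eqref{eq:split} yields $\mathfrak r\le C\mathfrak a(m+\mathfrak r)$. For small $\delta$ we absorb the last term, and conclude that on every neck
\begin{equation}\label{eq:Rbound}
|R_v|\le C\delta\,\varrho\,m .
\end{equation}

\emph{Step 5: conclusion.} The function $\varrho$ is bounded in $L^1(ds\,d\theta)$ and in $L^2(ds\,d\theta)$, independently of $t$. By \eqref{eq:dEz} and \eqref{eq:Rbound} we get $m\le C|c|+C\delta m$, and so $m\le C|c|$ for small $\delta$. Hence $\|R_v\|_{L^2(ds\,d\theta)}\le C\delta|c|$. Finally, $R_v$ has mean zero on each circle $\{s=\text{const}\}$. The Poincar\'e inequality on these circles gives
\[
\Big|\int R_v\cdot\psi\,ds\,d\theta\Big|\le\|R_v\|_{L^2(ds\,d\theta)}\|\psi_\theta\|_{L^2(ds\,d\theta)}\le C\delta|c|\,\|\psi\|
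\]
for all $\psi\in\dot H^1$. In view of \eqref{eq:dEz}, this proves the lemma.
\end{proof}

\section{An upper bound on the exponent}\label{s:example}

\begin{proof}[Proof of Proposition \ref{p:example}]
Let $q\in\Si$ not be a Weierstrass point, and let $\zeta$ be a coordinate centred at $q$. For each $h_0=\sum_{j=1}^k\lambda_j\zeta^{-j}$ there is a harmonic function $h:\Si\setminus\{q\}\to\C$ such that $h-h_0$ is smooth at $q$. Then $\bar\partial h=\bar\phi$ for a holomorphic one-form $\phi$ on $\Si$, which depends antilinearly on $h_0$. If $h_0\ne0$ then $\phi\ne0$, since no meromorphic function has its only pole at $q$ and of order at most the genus.

Imposing $k-1$ conditions, we find $h_0\ne0$ such that $\phi$ vanishes at $q$ to order at least $k-1$. By Stokes' theorem $\int\phi\wedge\bar\phi$ is a multiple of the residue of $h_0\phi$. So this residue is non-zero, and $h_0$ has a pole of order exactly $k$.

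For large $\lambda$ let $H=\lambda^{-k}h$ and $u_\lambda=\pi\circ H$. This is a smooth map of degree $k$ into the unit sphere. With $J=u_\lambda\cdot(\partial_{x_1}u_\lambda\times\partial_{x_2}u_\lambda)$ we have $\int J\,dx=4\pi k$ and $\frac12|\nabla u_\lambda|^2-J=8|H_{\bar\zeta}|^2(1+|H|^2)^{-2}$. Therefore
\[
E(u_\lambda)-\frac{4\pi k}3=\int\frac{8|H_{\bar\zeta}|^2}{(1+|H|^2)^2}\,dx=(C_\phi+o(1))\lambda^{-2k}\qquad\text{with }C_\phi>0 .
\]
The normal component of $dE(u_\lambda)$ has size $|\nabla u_\lambda|^2-2J=O(\lambda^{-2k})$. Up to sign, the tangential component is the tension field of $u_\lambda$. As $H$ is harmonic, it has size $16|H||H_\zeta||H_{\bar\zeta}|(1+|H|^2)^{-2}$. This is $O(\lambda^{-3k})$ away from $q$. Near $q$, $|H|$ is comparable to $|\lambda\zeta|^{-k}$, while $|H_\zeta|\le C|H|/|\zeta|$ and $|H_{\bar\zeta}|\le C\lambda^{-k}|\zeta|^{k-1}$. There the tangential component is at most
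\[
C\lambda^{-k}|\zeta|^{k-2}\min\big(|\lambda\zeta|^{2k},|\lambda\zeta|^{-2k}\big).
\]
Rescaling shows that $\|dE(u_\lambda)\|_{L^2}\le C\lambda^{1-2k}$. The inequality of Theorem \ref{t:main} thus requires $(2k-1)(1+\alpha)\le2k$.
\end{proof}

\appendix
\section{Palais--Smale sequences and bubble trees}

We use the following result of Brezis and Coron \cite[Theorem 1]{BC}, in the version for closed surfaces in \cite[Theorem A.1]{MRS}. By conformal invariance the choice of metric is irrelevant. We state it in fixed charts, which changes the bubbles only by linear reparametrisations.

\begin{theorem}\label{t:BC}
Let $u_n$ be a Palais--Smale sequence. After passing to a subsequence, $u_n$ converges weakly to a critical point $\om_0$, and there are finitely many non-constant critical points $\om^l$ on $\hat\C$, holomorphic coordinate discs $(V^l,\zeta)$ in $\Si$, points $\zeta_n^l\to0$ and radii $r_n^l\to0$ with
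\[
\Big\|du_n-d\om_0-\sum_l1_{V^l}\,d\Big[\om^l\Big(\frac{\zeta-\zeta_n^l}{r_n^l}\Big)\Big]\Big\|_{L^2}\to0 .
\]
\end{theorem}

\begin{proof}[Proof of Proposition \ref{p:PS}]
We arrange the bubbles into a tree in the usual way, compare \cite{Par}. We use the same chart for all bubbles that concentrate at the same point. For sequences of discs $S=(\zeta_n,r_n)$ and $S'=(\zeta_n',r_n')$ in one chart, write $S\le S'$ if $r_n+|\zeta_n-\zeta_n'|=O(r_n')$. Call $S$ and $S'$ equivalent if also $S'\le S$.

Consider the discs $S^l=(\zeta_n^l,r_n^l)$ and their joins $(\zeta_n^l,\ r_n^l+r_n^k+|\zeta_n^l-\zeta_n^k|)$. Pass to a subsequence along which all quotients of a radius, or of a difference of centres, by a radius converge in $\hat\C$. We add up bubbles with equivalent discs and discard constant sums. So we may assume that the $S^l$ are pairwise inequivalent, with each $\om^l$ a non-constant map of finite Dirichlet integral.

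Among the equivalence classes of the $S^l$ and their joins, the upper bounds of any class are totally ordered. Any two classes in the same chart have a least upper bound, namely the largest join of the discs $S^l$ involved. After adding a root above all classes we obtain a tree, and its non-root vertices without children are classes of discs $S^l$.

Choose representatives $(\zeta_n^v,r_n^v)$, using $S^l$ where possible, and set $\iota_v^n(\zeta)=\zeta_n^v+r_n^v\zeta$. With the convention $(\zeta^0_n,r^0_n)=(0,1)$, we have $\rho_{n,v}=r_n^v/r_n^{v'}\to0$, and $(\zeta_n^v-\zeta_n^{v'})/r_n^{v'}$ has a limit $q_v$. Two children of the same vertex have different nodes $q_v$, as otherwise their join would lie strictly below that vertex.

Let $\om_v=\om^l$ if $v$ is the class of $S^l$, and let $\om_v$ be constant for the other $v\neq0$. On $\iota_v^n(Q)$, with $Q\subset\Si_v^*$ compact, the Dirichlet integral of every other term in Theorem \ref{t:BC} tends to zero. So these terms are asymptotically orthogonal, and $u_n$ converges to $(\om_v)$ in the required sense. Testing $dE(u_n)$ with the maps $\psi^n$ of Section \ref{s:analysis} shows that each $\om_v$ is critical. Finally $\bar E=\frac16\lim\|u_n\|^2=\sum_vE(\om_v)$, and $E(\om_v)\in\frac{4\pi}3\N_0$ for $v\ne0$.
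\end{proof}

\begin{thebibliography}{99}
\bibitem{BM} E. Bierstone and P. D. Milman, Semianalytic and subanalytic sets, \emph{Publ. Math. IH\'ES} 67 (1988), 5--42.
\bibitem{BC} H. Brezis and J.-M. Coron, Convergence of solutions of $H$-systems or how to blow bubbles, \emph{Arch. Rational Mech. Anal.} 89 (1985), 21--56.
\bibitem{DPW} J. Dorfmeister, F. Pedit and H. Wu, Weierstrass type representation of harmonic maps into symmetric spaces, \emph{Comm. Anal. Geom.} 6 (1998), 633--668.
\bibitem{GLZ} A. Guerra, X. Lamy and K. Zemas, On the existence of degenerate solutions of the two-dimensional $H$-system, arXiv:2409.18068.
\bibitem{JXZ} T. Jin, J. Xiong and N. Zhou, \Loj--Simon inequalities near bubbling configurations for the Yamabe functional on bounded domains, arXiv:2608.30173.
\bibitem{Loj} S. \Loj, \emph{Ensembles semi-analytiques}, IH\'ES lecture notes, 1965.
\bibitem{MRS} A. Malchiodi, M. Rupflin and B. Sharp, \Loj{} inequalities near simple bubble trees, \emph{Amer. J. Math.} 146 (2024), 1361--1397; arXiv:2007.07017.
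\bibitem{MP} R. Mazzeo and F. Pacard, Constant mean curvature surfaces with Delaunay ends, \emph{Comm. Anal. Geom.} 9 (2001), 169--237.
\bibitem{Par} T. H. Parker, Bubble tree convergence for harmonic maps, \emph{J. Differential Geom.} 44 (1996), 595--633.
\bibitem{Poh} K. Pohlmeyer, Integrable Hamiltonian systems and interactions through quadratic constraints, \emph{Comm. Math. Phys.} 46 (1976), 207--221.
\bibitem{Rup1} M. Rupflin, \Loj{} inequalities for almost harmonic maps near simple bubble trees, \emph{Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire} 42 (2025), 807--850.
\bibitem{Rup2} M. Rupflin, Low energy levels of harmonic spheres in analytic manifolds, \emph{J. Funct. Anal.} 289 (2025), 111006.
\bibitem{RWW} M. Rupflin, A. Waldron and S. Woodward, Topping's conjecture for solutions of harmonic map flow with isolated bubbles, arXiv:2610.13746.
\bibitem{ST} B. Sharp and P. Topping, Decay estimates for Rivi\`ere's equation, with applications to regularity and compactness, \emph{Trans. Amer. Math. Soc.} 365 (2013), 2317--2339.
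\bibitem{Simon} L. Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems, \emph{Ann. of Math.} 118 (1983), 525--571.
\bibitem{Top} P. Topping, Repulsion and quantization in almost-harmonic maps, and asymptotics of the harmonic map flow, \emph{Ann. of Math.} 159 (2004), 465--534.
\bibitem{Tra} M. Traizet, Opening nodes and the DPW method, arXiv:1808.01366.
\bibitem{Uhl} K. Uhlenbeck, Harmonic maps into Lie groups (classical solutions of the chiral model), \emph{J. Differential Geom.} 30 (1989), 1--50.
\bibitem{Wal} A. Waldron, \Loj{} inequalities for maps of the 2-sphere, arXiv:2312.16686.
\bibitem{Wen} H. C. Wente, An existence theorem for surfaces of constant mean curvature, \emph{J. Math. Anal. Appl.} 26 (1969), 318--344.
\end{thebibliography}
\end{document}
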